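# Mean-field driven first-order phase transitions without reflection positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biskup, Chayes and Crawford proved that, for reflection-positive couplings, the physical magnetization minimizes the mean-field free energy up to an error proportional to a random-walk integral $\mathscr I$. We prove such a bound for all translation-invariant ferromagnetic couplings, provided the mean-field minimizers are nondegenerate. The error is $O(\sum_zJ_z^2+e^{-c/\mathscr I_\alpha})$, where $\mathscr I_\alpha\le\mathscr I$ is a smaller integral that is finite also for short-range couplings in $d=2$. For Kac couplings in $d\ge2$ we show that every first-order transition of the mean-field theory persists at large finite range. This second result needs no assumption on the minimizers and allows continuous symmetries. The proofs use neither reflection positivity nor contour expansions.

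## 1. Introduction

### 1.1 Motivation

A first-order transition can be proved by showing that the magnetization must avoid the values that mean-field theory disfavors. This method is due to Biskup and Chayes [4]. It was extended to long-range couplings by Biskup, Chayes and Crawford [5], whose main theorem is the bound

$$\Phi(m_\star)\le\inf\Phi+\tfrac12\beta n\kappa\,\mathscr I,\qquad \mathscr I=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\frac{\hat J(k)^2}{1-\hat J(k)}.\tag{1.1}$$

Here $\Phi$ is the mean-field free-energy function and $m_\star$ is an extremal magnetization. The proof rests on the infrared bound [10], so the couplings must be reflection positive (RP). This condition is not stable under perturbations, and it excludes even a constant coupling on a large box. Moreover, (1.1) is empty for short-range couplings in $d=2$, where $\mathscr I=\infty$.

Without RP, Kac couplings of large range $R$ have been treated model by model with contour methods. This was done for the Ising model [7, 8], for a continuum fluid [14], and by Gobron and Merola [12] for the Potts model, where the transition is located within $O(R^{-1/2})$ of its mean-field value. He, Jauslin, Lebowitz and Peled [13] allow general local free energies, but modify the Kac coupling to make it RP. For general couplings, convergence of the free energy to its mean-field value is known in wide generality [2, 15]. That does not imply coexistence, as it holds also for finite-range couplings in $d=1$.

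### 1.2 Models of interest

The spins $S_x$, $x\in\mathbb Z^d$, take values in a compact set $\Omega\subset\mathbb R^n$ with a priori probability measure $\mu_0$, not a point mass. Put $\kappa=\max_\Omega|S|^2$. The formal Hamiltonian is

$$\beta\mathscr H=-\beta\sum_{\langle x,y\rangle}J_{x,y}\,S_x\cdot S_y-\sum_xh(S_x),\qquad \beta>0,\ h\in C(\Omega).$$

The couplings are always *ferromagnetic*. By this we mean that $J_{x,y}=J_{y-x}$, $J_z=J_{-z}\ge0$, $J_0=0$, $\sum_zJ_z=1$, and the support of $J$ generates $\mathbb Z^d$. For $\alpha\in(1,2]$ define

$$\mathscr I_\alpha=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\frac{\hat J(k)^2}{2\sum_zJ_z|\sin(k\cdot z/2)|^\alpha},\qquad \hat J(k)=\sum_zJ_ze^{ik\cdot z}.$$

Then $\frac12\|J\|_2^2\le\mathscr I_\alpha\le\mathscr I_2=\mathscr I$. We show in Sect. 6 that

$$d\ge2\ \text{ and }\ J_z\ge cR^{-d}\text{ for }0<|z|_\infty\le R\quad\Longrightarrow\quad\mathscr I_{3/2}\le C(c,d)\|J\|_2^2.\tag{1.2}$$

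A *Kac coupling* has $J_z\propto\mathcal J(z/R)$ for $z\neq0$. Here $\mathcal J\ge0$ is even, almost everywhere continuous, bounded away from zero near the origin, and at most $C(1+|z|)^{-s}$ for some $s>d+1$. Box and Yukawa couplings are examples.

### 1.3 Outline of results

Our main result replaces the RP hypothesis in (1.1) by nondegeneracy of the mean-field minimizers. A second result treats arbitrary minimizers for Kac couplings. Both imply phase coexistence.

Both proofs give Gaussian domination up to a small error. We maximize the partition function over inhomogeneous external fields and over all ways of cutting the torus into pieces, with a penalty for each. Maximality in the field forces the local magnetization to concentrate. Maximality in the cuts forces each piece to be in a single phase. Random translates of such a piece can then be glued into a trial state on the whole torus, which shows that nothing was gained.

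### 1.4 Organization

Sect. 2 recalls the mean-field theory and Sect. 3 states the results. Sect. 4 treats general couplings, Sect. 5 treats Kac couplings, and Sect. 6 derives the phase transitions.

## 2. Mean-field theory

Let $\rho$ be the probability measure proportional to $e^h\mu_0$. Set $G(b)=\log\int e^{b\cdot S}d\rho$ and $I(m)=\sup_b\{b\cdot m-G(b)\}$, and define

$$\Phi(m)=I(m)-\tfrac\beta2|m|^2,\qquad \Psi(m)=\tfrac\beta2|m|^2-G(\beta m),\qquad T(m)=\nabla G(\beta m).$$

For linear $h$, this $\Phi$ is the function of [5] up to an additive constant. We have $0\le\nabla T\le\beta\kappa$.

Taking $b=\beta m$ shows that $\Psi\le\Phi$, with equality at fixed points of $T$. Since $\Psi$ is coercive and $\nabla\Psi(m)=\beta(m-T(m))$, the functions $\Phi$ and $\Psi$ have the same minimum and the same minimizers. "Minimizer" always means global minimizer. For a minimizer $m$, the measure $e^{\beta m\cdot S-G(\beta m)}\rho$ has mean $m$ and relative entropy $I(m)$. We call it the *spin law of $m$*.

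**Definition 2.1.** A minimizer $\bar m$ is *nondegenerate* if $\|\nabla T(\bar m)\|<1$. It is *attracting* if $|T(m)-\bar m|<|m-\bar m|$ for all $m\ne\bar m$ near $\bar m$.

Nondegeneracy says that the Hessian of $\Psi$ is positive definite, and it implies attraction. For $n=1$ every minimizer is attracting, because $\Psi$ is analytic and $T$ is monotone. If all minimizers are attracting, there are finitely many.

In general the minimizers form a compact real-analytic set. Such a set has finitely many connected components, and two points of one component are joined within it by a rectifiable path [3].

## 3. Main results

### 3.1 General theory

Fix $\alpha\in(1,2]$ and reference parameters $(\beta_0,h_0)$, with associated functions $\Phi_0,\Psi_0,T_0$. An *ergodic state* is a translation-invariant ergodic Gibbs measure $\mu$. We write

$$m_x=\sum_yJ_{x,y}S_y,\qquad m_\star=\mu(S_0).$$

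Every extremal magnetization in the sense of [5] belongs to an ergodic state. For vectors, Var and Cov are formed with the inner product.

**Theorem 3.1.** *Suppose that all minimizers of $\Phi_0$ are nondegenerate. There are constants $c,C>0$ and a neighborhood of $(\beta_0,h_0)$ in which the following holds. For every $d\ge1$, every ferromagnetic $J$ and every ergodic state,*

$$\Phi(m_\star)\le\inf\Phi+C\mathscr E,\qquad\text{where}\quad\mathscr E=\|J\|_2^2+e^{-c/\mathscr I_\alpha}.\tag{3.1}$$

*Moreover, $\Phi$ has a local minimizer $\bar m'$, the continuation of a minimizer of $\Phi_0$, such that*

$$\mu(|m_0-\bar m'|^2)+|m_\star-\bar m'|+\Phi(\bar m')-\inf\Phi\le C\mathscr E.\tag{3.2}$$

The constants do not depend on $d$ or $J$, and $\mathscr E\le C\mathscr I_\alpha\le C\mathscr I$. In the situation of (1.2), $\mathscr E\le C\|J\|_2^2$. This order is optimal in (3.2), since $\operatorname{Var}(m_0)\ge c\|J\|_2^2$ always (Remark 4.7).

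Degenerate minimizers are covered in qualitative form. In particular, scalar spins need no hypothesis.

**Theorem 3.2.** *Suppose that all minimizers of $\Phi_0$ are attracting, and let $\epsilon>0$. There are $\epsilon_0>0$ and a neighborhood of $(\beta_0,h_0)$ in which the following holds. If $\mathscr I_\alpha\le\epsilon_0$, every ergodic state satisfies $\Phi(m_\star)\le\inf\Phi+\epsilon$, and $\mu(|m_0-\bar m|^2)\le\epsilon$ for some minimizer $\bar m$ of $\Phi_0$.*

### 3.2 Kac couplings

**Theorem 3.3.** *Let $d\ge2$, fix $\mathcal J$, and let $M_1,\dots,M_q$ be the components of the set of minimizers of $\Phi_0$. For each $\epsilon>0$ there are $R_0$ and a neighborhood of $(\beta_0,h_0)$ in which the following holds. If $R\ge R_0$, every ergodic state satisfies $\mu(\operatorname{dist}(m_0,M_i)^2)\le\epsilon$ for some $i$.*

### 3.3 First-order transitions and the Potts model

Consider a continuous path $t\mapsto(\beta_t,h_t)$, $t\in[-1,1]$. We say that mean-field theory has a *first-order transition* on this path if

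$$\{(t,m):m\text{ minimizes }\Phi_t\}=\mathcal M^-\cup\mathcal M^+,$$

where $\mathcal M^\pm$ are disjoint closed sets and $\mathcal M^\pm$ has no point with $t=\mp1$.

**Corollary 3.4.** *Suppose that mean-field theory has a first-order transition, and let $\epsilon>0$. Assume one of the following:*

*(a) all minimizers along the path are attracting and $\mathscr I_\alpha$ is sufficiently small;*

*(b) $d\ge2$ and $J$ is a Kac coupling with $R$ sufficiently large.*

*Then for some $t$ there are two distinct ergodic states $\mu^\pm$ with $\mu^\pm\big(\operatorname{dist}((t,m_0),\mathcal M^\pm)\big)\le\epsilon$.*

The $q$-state Potts model has $\Omega=\{e_1,\dots,e_q\}\subset\mathbb R^q$, uniform $\mu_0$ and $h=0$. For $q\ge3$ its mean-field transition is at $\beta_{\rm MF}=2\frac{q-1}{q-2}\log(q-1)$.

**Corollary 3.5.** *Let $q\ge3$. For every ferromagnetic $J$ with $\mathscr I_\alpha$ sufficiently small, the Potts model has $q+1$ ergodic states at some $\beta$ with $|\beta-\beta_{\rm MF}|\le C\mathscr E$. Their magnetizations are within $C\mathscr E$ of the $q+1$ minimizers at $\beta_{\rm MF}$.*

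For Kac couplings in $d\ge2$ the error is $O(R^{-d})$, compared with $O(R^{-1/2})$ in [12].

### 3.4 Discussion

Some hypothesis on the minimizers is necessary in Theorem 3.1. For the $O(2)$ model with finite-range Kac couplings in $d=2$, the Mermin–Wagner theorem gives $m_\star=0$. Yet $\mathscr I_{3/2}\to0$, and $\Phi(0)>\inf\Phi$ for large $\beta$.

This example leaves open whether (1.1) holds, with $\mathscr I$ itself, for all ferromagnetic couplings and all spin models. We do not prove that statement. It would give continuous symmetry breaking for general non-RP couplings, a problem for which the known approach to non-abelian models is multiscale analysis [1]. Theorem 3.3 determines the component $M_i$, which suffices for first-order transitions, but not a point in it. Also, unlike [5], we do not allow negative couplings, and our constants are not explicit.

## 4. Proofs: General theory

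We use standard facts about Gibbs measures from [11]. On a torus of side $L$, a coupling is restricted to $|z|_\infty<L/2$ and renormalized to total mass one. We keep the same symbol, since the change vanishes in $\ell^1$ as $L\to\infty$. The torus partition function, relative to $\rho$, is $Z$, and the Gibbs expectation is $E_{\mathbb T}$. We write $H(\nu)$ for the entropy of $\nu$ relative to the product of copies of $\rho$.

### 4.1 Convexity bounds

The first lemma is a familiar estimate; compare [2, 9].

**Lemma 4.1.** *Let $\nu$ be a Gibbs measure with couplings between $0$ and $J_{x,y}$ and arbitrary linear fields. Put $\hat S_x=E_\nu(S_x\mid S_y,\,y\ne x)$ and $\Delta_x=S_x-\hat S_x$. For $x\ne y$ and $0\le f\le J_{x,\cdot}$,*

$$\operatorname{Cov}(S_x,S_y)\le\operatorname{Cov}(\hat S_x,\hat S_y)+CJ_{x,y},\qquad\Big\|\sum_yf_y\Delta_y\Big\|_{L^2(\nu)}\le C\|J\|_2.$$

*Proof.* The variable $\Delta_x$ is orthogonal to every function not involving $S_x$. Changing $S_x$ changes $\hat S_y$ by at most $CJ_{x,y}$. Hence $|E\,\Delta_x\cdot\hat S_y|\le CJ_{x,y}$. Now use the identities

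$$\operatorname{Cov}(S_x,S_y)=\operatorname{Cov}(\hat S_x,\hat S_y)+E\,\hat S_x\cdot\Delta_y,\qquad E\,\Delta_x\cdot\Delta_y=-E\,\Delta_x\cdot\hat S_y,$$

and the bound $\sum f_yf_{y'}J_{y,y'}\le\|f\|_2^2$. ∎

The second lemma is from [5, Sect. 4.1] and does not use RP.

**Lemma 4.2.** *Every translation-invariant Gibbs state satisfies $\Phi(m_\star)\le\inf\Phi+\frac12\beta^2\kappa\operatorname{Var}(m_0)$.*

*Proof.* By the variational principle, tested on product measures, the free-energy density of $\mu$ is at most $\inf\Phi$. It is at least

$$I(m_\star)-\tfrac\beta2\mu(S_0\cdot m_0)=\Phi(m_\star)-\tfrac\beta2\operatorname{Cov}(S_0,m_0).$$

Finally, $\operatorname{Cov}(S_0,m_0)=\operatorname{Cov}(T(m_0),m_0)\le\beta\kappa\operatorname{Var}(m_0)$. ∎

### 4.2 The penalty on external fields

Let $Q$ be a ferromagnetic coupling. In this section it will be $J$. In Sect. 5 it will be the nearest-neighbor coupling on a lattice of blocks. On $\mathbb Z^d$ or on a torus $\mathbb T$, define

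$$(Af)_x=\sum_{l\ge1}l^{-1-\alpha}\sum_zQ_z(f_x-f_{x+lz}).$$

For $0<t\le\pi$, the terms with $l\le\pi/t$ give $\sum_ll^{-1-\alpha}(1-\cos lt)\ge2\pi^{-2}t^\alpha$. So the symbol of $A$ satisfies

$$\hat A(k)\ge4\pi^{-2}\sum_zQ_z|\sin(k\cdot z/2)|^\alpha.\tag{4.1}$$

For $Q=J$ this gives $\int\hat J^2/\hat A\le5\mathscr I_\alpha$. Integrals over $k$ are normalized throughout.

For a partition $\Pi$ of $\mathbb T$, write $x\sim y$ if $x$ and $y$ lie in the same part, and put

$$|\Pi|=\sum_{x,z}Q_z\mathbf 1\{x\not\sim x+z\}.$$

For $K>0$, $\delta,\tau\in(0,1)$ and a vector field $a$ on $\mathbb T$, define the penalty

$$P(a)=\frac1{2K}\langle a,(A+\tau)^{-1}a\rangle+\delta\sum_x|a_x|.$$

**Lemma 4.3.** *Let $u$ be a vector field on $\mathbb T$. The constants below depend only on $\alpha$ and on a bound for $\|u\|_\infty$.*

*(1) If $a$ maximizes $\langle a,u\rangle-P(a)$, then $\|a\|_\infty\le CK$.*

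*(2) If $\|u-v\|_\infty\le\delta$ and $v$ is constant on the parts of $\Pi$, then $\langle a,u\rangle-P(a)\le CK(|\Pi|+\tau|\mathbb T|)$ for all $a$.*

*(3) Let $\xi$ be a random field such that, for some $a$, $\log Ee^{\langle a',\xi\rangle}\le P(a+a')-P(a)$ for all $a'$. Let $f\ge0$, $\sum_x f_x\le1$ and $g=\langle f,(A+\tau)^{-1}f\rangle$. Then each coordinate of $\sum_xf_x\xi_x$ is within $\delta+t$ of a constant, except with probability at most $2e^{-Kt^2/(2g)}$.*

*Proof.* (1) The optimality condition is $a=K(A+\tau)(u-\psi)$ with $\|\psi\|_\infty\le\delta$.

(2) The left side is at most

$$\langle a,v\rangle-\tfrac1{2K}\langle a,(A+\tau)^{-1}a\rangle\le\tfrac K2\langle v,(A+\tau)v\rangle.$$

If $x\not\sim x+lz$, then one of the $l$ intermediate steps changes part. Therefore $\langle v,Av\rangle\le2\|v\|_\infty^2|\Pi|\sum_ll^{-\alpha}$. The series converges because $\alpha>1$.

(3) Take $a'=\lambda f$. The right side is at most a linear function of $\lambda$ plus $\delta|\lambda|+g|\lambda|^2/(2K)$. Apply Chernoff's bound. ∎

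The next lemma passes from tori to all ergodic states.

**Lemma 4.4.** *Let $\xi_x$, $x\in\mathbb Z^d$, be the translates by $bx$ of a bounded local observable, where $b\in\mathbb N$. Suppose that for every $\tau$ and all sufficiently large tori $\mathbb T$ of indices $x$,*

$$\log E_{\mathbb T}\,e^{\langle a,\xi\rangle}\le P(a)+C'\tau|\mathbb T|\quad\text{for all }a,\tag{4.2}$$

*with $C'$ independent of $\tau$ and $\mathbb T$. Let $\mu$ be a $b\mathbb Z^d$-ergodic Gibbs state and $f$ a probability vector. Then*

$$\log\mu\Big(e^{\lambda\cdot(\sum_xf_x\xi_x-\mu(\xi_0))}\Big)\le2\delta|\lambda|+\frac{|\lambda|^2}{2K}\int\frac{|\hat f|^2}{\hat A}.$$

*Proof.* For finitely supported $\varphi\ge0$ put

$$X=\lambda\cdot\sum_x(A\varphi)_x\xi_x-\frac{|\lambda|^2}{2K}\langle\varphi,A\varphi\rangle-\delta|\lambda|\,\|A\varphi\|_1.$$

Let $B$ be an integer exceeding the diameter of the support of $\varphi$, and let the side $L$ of $\mathbb T$ be a multiple of $B$. For $y\in B\mathbb Z^d/L\mathbb Z^d$, let $\varphi_y$ and $X_y$ be the translates of $\varphi$ and $X$ on the torus.

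Given a set $\mathcal Y$ of such $y$, apply (4.2) to $a=\lambda A\sum_{y\in\mathcal Y}\varphi_y$. We have $A(A+\tau)^{-1}A\le A$. Also $\langle\varphi_y,A\varphi_{y'}\rangle\le0$ for $y\ne y'$, since the supports are disjoint. Hence $E_{\mathbb T}\exp\sum_{y\in\mathcal Y}X_y\le e^{C'\tau|\mathbb T|}$. Averaging over a Bernoulli set $\mathcal Y$ of density $p$ gives

$$E_{\mathbb T}\prod_y(1-p+pe^{X_y})\le e^{C'\tau|\mathbb T|}.$$

By the DLR equations, the marginal of $\mu$ on a box has density $e^{o(L^d)}$ with respect to the torus measure. Jensen's inequality and $L\to\infty$ yield

$$B^{-d}\mu\big(\log(1-p+pe^X)\big)\le C'\tau.$$

Let $\tau\downarrow0$, divide by $p$, and let $p\downarrow0$. This gives $\mu(e^X)\le1$, which extends by continuity to all summable $\varphi\ge0$.

Now take $\varphi=(A+\tau)^{-1}f$. Then $A\varphi=f-\tau\varphi$, where $\tau\varphi$ is a probability vector, and $\langle\varphi,A\varphi\rangle\le\int|\hat f|^2/\hat A$. Since $\hat A(k)>0$ for $k\ne0$, ergodicity and the spectral theorem give $\sum_x\tau\varphi_x\xi_x\to\mu(\xi_0)$ in $L^2(\mu)$ as $\tau\downarrow0$. The claim follows by bounded convergence. ∎

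### 4.3 Cutting and gluing

For a measure $\nu$ on torus configurations let $u_x=E_\nu S_x$, and set

$$c_{xy}=S_x\cdot S_y-\tfrac12|u_x|^2-\tfrac12|u_y|^2.$$

Then $Ec_{xy}=\operatorname{Cov}(S_x,S_y)-\frac12|u_x-u_y|^2$. Define

$$F_\Pi(\nu)=H(\nu)-\frac\beta2E_\nu\Big[\sum_x|u_x|^2+\sum_{x\sim y}J_{x,y}c_{xy}\Big].\tag{4.3}$$

Sums over pairs are over ordered pairs. For $V\subset\mathbb T$, let $F_V(\nu)$ be the same expression with the marginal $\nu_V$ and with all sums over $x,y\in V$. Superadditivity of relative entropy gives $F_\Pi\ge\sum_{V\in\Pi}F_V$. For the trivial partition, (4.3) is the usual free energy $F(\nu)$, whose minimum is $-\log Z$.

We glue by Matheron's dead-leaves construction [16]. Given a nonempty $V$, take independent uniform $t_1,t_2,\ldots\in\mathbb T$. Assign each site to the first translate $V+t_k$ that covers it. This defines a random partition $\Pi'$. Fill the $k$-th part with the corresponding spins of an independent sample of $\nu_V$, translated by $t_k$. Let $\nu'$ be the resulting measure, given the $t_k$, and write $\mathbb E$ for the average over the $t_k$.

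**Lemma 4.5.** *Put $p_z=|V\setminus(V-z)|$, $\operatorname{Per}V=\sum_zQ_zp_z$ and $c(x,y)=J_{x,y}Ec_{xy}$. Suppose that $c(x,x+z)\le\epsilon_z$ on $V$, with $\epsilon_z\ge0$. Then*

$$\mathbb E|\Pi'|\le\frac{2|\mathbb T|}{|V|}\operatorname{Per}V,\qquad\mathbb EF_{\Pi'}(\nu')\le\frac{|\mathbb T|}{|V|}\Big(F_V(\nu)+\frac\beta2\sum_z\epsilon_zp_z\Big).$$

*Proof.* Each site of $\mathbb T$ receives a uniformly distributed point of $V$. This gives the term with $|u_x|^2$ exactly.

For the entropy we argue as in Shearer's inequality. Order $V$, and let $\mathsf h_x$ be the relative entropy of $S_x$ conditional on the preceding spins. Conditioning increases relative entropy, so $H(\nu_U)\le\sum_{x\in U}\mathsf h_x$ for $U\subset V$, with equality for $U=V$. Thus $\mathbb EH(\nu')\le|\mathbb T|H(\nu_V)/|V|$.

In the first translate that covers $y$ or $y+z$, the position of $y$ is uniform on $V\cup(V-z)$, a set of size $|V|+p_z$. Hence $y\not\sim y+z$ with probability $2p_z/(|V|+p_z)$. The expected contribution of this pair to the last sum in (4.3) is

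$$\frac1{|V|+p_z}\sum_{x,\,x+z\in V}c(x,x+z)\ \ge\ \frac1{|V|}\Big(\sum_{x,\,x+z\in V}c(x,x+z)-\epsilon_zp_z\Big).$$

Sum over $y$ and $z$. ∎

This lemma plays the role that the upper bound on partition functions plays in Zahradník's version of Pirogov–Sinai theory [17].

### 4.4 Approximate Gaussian domination

**Proposition 4.6.** *Suppose that all minimizers of $\Phi_0$ are attracting. For every sufficiently small $\delta$ there are $K,\epsilon_0>0$ and a neighborhood of $(\beta_0,h_0)$ in which (4.2) holds, with $Q=J$ and $\xi=S$, whenever $\mathscr I_\alpha\le\epsilon_0$. Consequently every ergodic state satisfies*

$$\log\mu\big(e^{\lambda\cdot(m_0-m_\star)}\big)\le2\delta|\lambda|+3\mathscr I_\alpha|\lambda|^2/K.\tag{4.4}$$

*Proof.* Choose $r>0$ so that the minimizers $\bar m_i$ of $\Phi_0$ are at least $4r$ apart, and $|T_0(m)-\bar m_i|<|m-\bar m_i|$ for $0<|m-\bar m_i|\le2r$. There is $\phi>0$ such that, for all nearby parameters, $\Phi\ge\inf\Phi+\phi$ outside the balls $B(\bar m_i,r)$.

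Below, $C$ does not depend on $\delta$ or $K$, and $K\le\delta^2$. The symbol $o(1)$ refers to $\mathscr I_\alpha\to0$ and $(\beta,h)\to(\beta_0,h_0)$ at fixed $\delta$ and $K$. It is uniform in $d$, $J$ and $\tau$, once $L$ is large enough.

Let $(\Pi,a,\nu)$ maximize

$$\mathscr L(\Pi,a,\nu)=-F_\Pi(\nu)+\langle a,u\rangle-P(a)-\delta|\Pi|.$$

A maximizer exists because $P$ is coercive and $H$ is lower semicontinuous. For the trivial partition and any $a$, the supremum over $\nu$ equals $\log Z+\log E_{\mathbb T}e^{\langle a,S\rangle}-P(a)$. It therefore suffices to prove

$$\max\mathscr L\le\log Z+CK\tau|\mathbb T|.\tag{4.5}$$

By Lemma 4.3(1), $\|a\|_\infty\le CK$.

*Step 1: concentration.* Put $d_x=\sum_{y\not\sim x}J_{x,y}$. Then

$$-F_\Pi(\nu)=-H(\nu)+\frac\beta2\sum_{x\sim y}J_{x,y}E\,S_x\cdot S_y+\frac\beta2\sum_xd_x|u_x|^2.$$

The last sum is convex in $u$. Replacing it by its tangent at the maximizer lowers $\mathscr L$ and preserves its value at the maximizer. So the same triple maximizes the linearized functional.

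Optimizing that functional over $\nu$ shows that $\nu$ is the Gibbs measure with couplings $J_{x,y}\mathbf 1_{x\sim y}$ and fields $a_x+\beta d_xu_x$. Comparing $a$ with $a+a'$ then gives

$$\log E_\nu e^{\langle a',S\rangle}\le P(a+a')-P(a).$$

The conditional means are

$$\hat S_x=T(\tilde m_x+a_x/\beta),\qquad\tilde m_x=\sum_{y\sim x}J_{x,y}S_y+d_xu_x.$$

Apply Lemma 4.3(3) to $f_y=J_{x,y}\mathbf 1_{y\sim x}$. The entries of $(A+\tau)^{-1}$ are nonnegative, so $g$ is at most its value for $f=J_{x,\cdot}$. By convergence of Riemann sums and (4.1), that value is at most $6\mathscr I_\alpha$ for large $L$. Thus, uniformly in $x$,

$$\nu\big(|\tilde m_x-E\tilde m_x|>3\sqrt n\,\delta\big)=o(1).\tag{4.6}$$

Since $\|J\|_2=o(1)$, Lemma 4.1 now gives

$$Ec_{xy}\le C\delta^2-\tfrac12|u_x-u_y|^2\qquad(x\ne y).\tag{4.7}$$

*Step 2: each part lies in one well.* Make $x$ a singleton part, and resample $S_x$ independently from the spin law of a minimizer of $\Phi$. We have $H(\nu)\ge H(\nu_{\mathbb T\setminus\{x\}})+I(u_x)$. By (4.7), $\mathscr L$ therefore increases by at least

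$$\Phi(u_x)-\inf\Phi-C\delta^2-CK-2\delta.$$

This cannot be positive. For small $\delta$, every $u_x$ thus lies in one of the balls $B(\bar m_i,r)$.

Next refine $\Pi$ according to the index $i$, keeping $a$ and $\nu$. Newly separated pairs have $|u_x-u_y|\ge2r$. If their total weight is $w$, then (4.7) shows that $\mathscr L$ increases by at least $(\beta r^2-C\delta^2-\delta)w$. Hence $w=0$, and the refined triple is also a maximizer. We may assume that $i$ is constant on each part.

*Step 3: each part is close to the bottom of its well.* Fix a part $V$ with minimizer $\bar m$. By compactness there is $\vartheta=\vartheta(\delta)<1$ such that

$$|T_0(m)-\bar m|\le\vartheta|m-\bar m|+(1-\vartheta)\delta/2\qquad\text{for }|m-\bar m|\le2r.$$

Put $s=\max_{x\in V}\|\tilde m_x-\bar m\|_2$ and $s'=\max_{x\in V}\|\hat S_x-\bar m\|_2$. Write $S_y=\hat S_y+\Delta_y$ and $u_x=E\hat S_x$. Lemma 4.1 then gives $s\le s'+o(1)$.

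The mean $E\tilde m_x$ is a convex combination of the $u_y$, $y\in V$, so it lies in $B(\bar m,r)$. By (4.6), $|\tilde m_x-\bar m|\le2r$ with probability $1-o(1)$. Therefore

$$s'\le\vartheta s+(1-\vartheta)\delta/2+CK+o(1).$$

Choosing $K$ small in terms of $\delta$, we obtain $s'\le\delta$. In particular, $|u_x-\bar m|\le\delta$ on $V$.

*Step 4: gluing.* Apply Lemma 4.5 to $V$ with $\epsilon_z=C\delta^2J_z$. Under $\nu'$, spins in different parts of $\Pi'$ are independent and their means differ by at most $2\delta$. Thus

$$-\log Z\le F(\nu')\le F_{\Pi'}(\nu')+\beta\delta^2|\Pi'|.$$

Averaging gives

$$-\frac{|V|}{|\mathbb T|}\log Z\le F_V(\nu)+C\delta^2\operatorname{Per}V.$$

Summing over $V$, we get $-F_\Pi(\nu)\le\log Z+C\delta^2|\Pi|$. By Step 3, Lemma 4.3(2) applies to $u$. Hence

$$\max\mathscr L\le\log Z+(C\delta^2+CK-\delta)|\Pi|+CK\tau|\mathbb T|.$$

For small $\delta$ this is (4.5). Finally, (4.4) is Lemma 4.4 with $f=J$. ∎

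### 4.5 Proofs of the mean-field bounds

*Proof of Theorem 3.2.* For small $\epsilon_0$, (4.4) implies $\operatorname{Var}(m_0)\le C\delta^2$. Lemma 4.2 gives $\Phi(m_\star)\le\inf\Phi+C\delta^2$. Since $\Phi-\Phi_0$ is uniformly small and $\Phi_0$ is lower semicontinuous, $m_\star$ is close to a minimizer of $\Phi_0$. Take $\delta$ and the neighborhood small. ∎

*Proof of Theorem 3.1.* Choose $r$ and the neighborhood so that $\|\nabla T\|\le\vartheta<1$ on each ball $B(\bar m_i,2r)$ and $T$ has a fixed point in each. Fix $\delta\le r/(4\sqrt n)$.

We may assume that $\mathscr I_\alpha$ is small, since otherwise the assertions hold by enlarging $C$. By Theorem 3.2, $|m_\star-\bar m_i|\le r$ for some $i$. By (4.4),

$$\mu\big(|m_0-\bar m_i|>2r\big)\le2n\,e^{-c/\mathscr I_\alpha}.$$

Let $\bar m'$ be the fixed point in this ball. We have

$$m_0-\bar m'=\sum_yJ_y\big(T(m_y)-\bar m'\big)+\sum_yJ_y\Delta_y.$$

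Translation invariance and Lemma 4.1 yield

$$\|m_0-\bar m'\|_2\le\vartheta\|m_0-\bar m'\|_2+Ce^{-c/(2\mathscr I_\alpha)}+C\|J\|_2.$$

So $\mu(|m_0-\bar m'|^2)\le C\mathscr E$, and Lemma 4.2 gives (3.1).

Expanding $m_\star=\mu(T(m_0))$ about $\bar m'$ gives $(1-\nabla T(\bar m'))(m_\star-\bar m')=O(\mathscr E)$. Finally, $\Psi$ is convex on the ball, so $\Phi(\bar m')=\Psi(\bar m')\le\Psi(m_\star)\le\Phi(m_\star)$. This proves (3.2). ∎

**Remark 4.7.** We have $\operatorname{Cov}(m_0,\sum_yJ_y\Delta_y)=\sum_yJ_y^2\,\mu(|\Delta_y|^2)\ge c\|J\|_2^2$. Lemma 4.1 and Cauchy–Schwarz then give $\operatorname{Var}(m_0)\ge c\|J\|_2^2$.

## 5. Proofs: Kac couplings

We follow the same scheme, but the field now couples to the index of the component. Two pieces in the same component may have different orientations, so their seam must be smoothed.

### 5.1 Coarse graining

We use the coarse graining of Lebowitz and Penrose [15]. A small $\theta>0$ and integers $N\ll w\ll W$ will be fixed, with $W$ an even multiple of $w$. Constants $C$ do not depend on these four numbers. The symbol $o(\cdot)$ refers to $R\to\infty$ and $(\beta,h)\to(\beta_0,h_0)$ with them fixed, uniformly in large tori.

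After changing $R$ by a bounded factor, we may assume that $J_z\ge cR^{-d}$ for $0<|z|_\infty\le2R$, and that $R$ is a multiple of an integer $\ell$ with $\ell\to\infty$ and $\ell/R\to0$. Put

$$[z]=1+|z|_\infty/R,\qquad\omega_z=\max_{|v|_\infty\le2\ell}|J_{z+v}-J_z|.$$

Dominated convergence gives $\sum_z[z]\omega_z=o(1)$.

Tile the lattice by nested grids of *cells*, *units*, *patches* and *blocks*, of sides $\ell$, $R$, $wR$ and $WR$. Now $\mathbb T$ is the torus of blocks, $Q$ is its nearest-neighbor coupling, and $\alpha=3/2$. By (4.1), $\int1/\hat A<\infty$, because $d\ge2$. Partitions are made of blocks.

In this section $u_x$ is the *average of $S$ over the cell containing $x$*. With this change, define $c_{xy}$, $F_\Pi$ and $F_V$ as in (4.3). Lemma 4.5 holds with the same proof for blocks, with $c(B,B')=\sum_{x\in B,y\in B'}J_{x,y}Ec_{xy}$.

Let $f_0=\min\Psi_0$ and $U=\Psi_0-f_0$. For cells $\mathsf C,\mathsf C'$ we have

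$$\Big|\sum_{\mathsf C\times\mathsf C'}J_{x,y}\big(c_{xy}+\tfrac12|u_x-u_y|^2\big)\Big|\le C\sum_{\mathsf C\times\mathsf C'}\omega_{y-x},\tag{5.1}$$

$$H(\nu_{\mathsf C})-\frac\beta2\sum_{x\in\mathsf C}E|u_x|^2\ge\sum_{x\in\mathsf C}\big(f_0+EU(u_x)\big)-o(\ell^d).\tag{5.2}$$

The sum in (5.1) vanishes if $J$ is replaced by its average over $\mathsf C\times\mathsf C'$, which proves (5.1).

For (5.2), bound $\beta_0|u|^2-G_0(\beta_0u)$ by $\max_b\{b\cdot u-G_0(b)\}+\epsilon$, with $b$ in a fixed finite net. At the reference parameters, the exponential of $\ell^d$ times this maximum has a priori expectation at most the size of the net. The entropy inequality gives (5.2).

If the spins in $\mathsf C$ are independent with the spin law of a minimizer $v$ of $\Phi_0$, then the left side of (5.2) is $(f_0+o(1))\ell^d$, and $E|u_x-v|^2=o(1)$.

For a union $D$ of cells, define the excess free energy

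$$\mathcal G_D=\sum_{x\in D}U(u_x)+\frac\beta4\sum_{x,y\in D}J_{x,y}|u_x-u_y|^2.$$

Choose a finite $\sqrt\theta/4$-net in each $M_i$. A block $B$ has *type $i$* if

$$\sum_{x\in B}|u_x-\bar u_x|^2\le\theta|B|$$

for some $\bar u$ that is constant on patches and takes values in the net of $M_i$. For small $\theta$ a block has at most one type.

**Lemma 5.1.** *There is $c_0>0$ such that the following holds for small $\theta$, any $w$, and $W\ge W_0(\theta,w)$. Let $D$ be one block or two blocks sharing a face. If $\mathcal G_D\le c_0\theta^{1-1/d}W^{d-1}R^d$, then the blocks of $D$ have a common type.*

*Proof.* Label each unit by the component nearest to its average of $u$. On two adjacent units, $R^{-d}\mathcal G$ controls both the variance of $u$ and the average of $U(u)$. So adjacent units with different labels contribute at least $cR^d$. There are thus at most $Cc_0\theta^{1-1/d}W^{d-1}$ such pairs.

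The edge-isoperimetric inequality in a box of bounded aspect ratio states that $|\partial E|\ge c\min(|E|,|E^c|)^{1-1/d}$; see [6]. It follows that one label $i$ occupies all but a fraction $Cc_0^{d/(d-1)}\theta$ of the units.

Also $\mathcal G_D/|D|\le C/W$. By the Poincaré inequality on patches, the mean-square distance from $u$ to some function that is constant on patches and takes values in $\bigcup_jM_j$ tends to zero as $W\to\infty$. This function lies in $M_i$ outside a fraction of $D$ that is at most $Cc_0^{d/(d-1)}\theta$ plus a term vanishing as $W\to\infty$. Round it to the net of $M_i$, and take $c_0$ small and $W$ large. ∎

### 5.2 Smoothing the seams

**Lemma 5.2.** *Given $\theta$, one can choose $w$ so that the following holds for all large $W$. If under $\nu$ every block has the same type $i$ with probability $1-o(1)$, then for every $\Pi$,*

$$-\log Z\le F_\Pi(\nu)+\big(C\theta W^{d-1}R^d+o(R^d)\big)|\Pi|.$$

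*Proof.* Fix a base point in $M_i$. Join it to each net point $m$ by a path $\Gamma_m:[0,1]\to M_i$ with $\Gamma_m(1)=m$. These paths can be taken $\Lambda$-Lipschitz, with $\Lambda=\Lambda(\theta)$. In each block let $\bar u$ be a best approximation to $u$ as in the definition of type $i$. Then $E\sum_{x\in B}|u_x-\bar u_x|^2\le2\theta|B|$.

Let $D_x$ be the $\ell^\infty$-distance, counted in units, from the unit of $x$ to the nearest unit in another part. Take $W\ge6N$. As in De Giorgi's slicing argument, choose $j$ uniformly from $\{1,\dots,W/2\}$, and set

$$t_x=\min\{1,(D_x-j)_+/N\},\qquad\tilde v_x=\Gamma_{\bar u_x}(t_x),\qquad Y=\{x:t_x<1\}.$$

Sites with $D_x\le W$, including all of $Y$, lie in blocks that touch another part. There are at most $C|\Pi|$ such *boundary blocks*.

Sample $S$ from $\nu$. Keep the spins outside $Y$, and resample those in $Y$ independently from the spin laws of the $\tilde v_x$. Call the resulting measure $\nu''$. Put $v=\tilde v$ on $Y$ and $v=u$ outside $Y$. Let $\mathcal P$ consist of the pairs that meet $Y$ or lie in different parts.

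By the chain rule and convexity, $H(\nu'')$ is at most $H(\nu_{Y^c})$ plus the expected entropies of the resampled spins. On the other hand, $H(\nu)\ge H(\nu_{Y^c})+\sum_{\mathsf C\subset Y}H(\nu_{\mathsf C})$. Hence (5.1) and (5.2) give

$$-\log Z\le F(\nu'')\le F_\Pi(\nu)+\frac\beta4E\sum_{\mathcal P}J_{x,y}|v_x-v_y|^2+o(R^d)|\Pi|.\tag{5.3}$$

It remains to bound the sum in (5.3), averaged over $j$. Write $\Sigma=W^{d-1}R^d|\Pi|$ and $y=x+z$. Pairs with $t_x=t_y=0$ contribute nothing. We call the other pairs of $\mathcal P$ *active*.

If $x\sim y$, then $|D_x-D_y|\le[z]$. If $x\not\sim y$, then $D_x,D_y\le[z]$. In either case a given pair is active for at most $N+[z]$ values of $j$.

*Far pairs, $|z|_\infty>NR$.* For fixed $z$, at most $C[z]\Sigma$ pairs lie in different parts. The other active pairs meet a boundary block, so their average number is also at most $C[z]\Sigma$. The far pairs thus contribute at most

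$$C\Sigma\sum_{|z|_\infty>NR}J_z[z].$$

*Near pairs, $|z|_\infty\le NR$.* Both sites of an active pair now lie in boundary blocks. We use

$$|v_x-v_y|^2\le3|\tilde v_x-\tilde v_y|^2+3|u_x-\bar u_x|^2\mathbf 1_{x\notin Y}+3|u_y-\bar u_y|^2\mathbf 1_{y\notin Y}.$$

The event that $(x,y)\in\mathcal P$ and $x\notin Y$ occurs for at most $[z]$ values of $j$. The last two terms therefore contribute at most $C\theta\Sigma$.

If $x$ and $y$ are in the same patch, then $|\tilde v_x-\tilde v_y|\le\Lambda[z]/N$. The proportion of $x$ for which they are in different patches is at most $C[z]/w$. Since a near pair is active with probability at most $CN/W$, the first term contributes at most

$$C\Sigma\Big(\frac{\Lambda^2}N\sum_{|z|_\infty\le NR}J_z[z]^2+\frac Nw\Big).$$

Because $s>d+1$, both $\sum_{|z|_\infty>NR}J_z[z]$ and $N^{-1}\sum_{|z|_\infty\le NR}J_z[z]^2$ tend to zero as $N\to\infty$, uniformly in $R$. Choosing first $N$ and then $w$ makes the total at most $C\theta\Sigma$. ∎

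### 5.3 Proof of Theorem 3.3

Let $\eta_B=e_i\in\mathbb R^q$ if $B$ has type $i$, and $\eta_B=0$ if it has no type. Take $\delta=1/10$, $K=\sqrt R$ and $\gamma=\theta^{1-1/(2d)}$. Let $(\Pi,a,\nu)$ maximize

$$\mathscr L=-F_\Pi(\nu)+\langle a,E_\nu\eta\rangle-P(a)-\gamma W^{d-1}R^d|\Pi|.$$

Apart from the entropy, this functional is affine in $\nu$. So the maximum is attained, $\nu$ is a Gibbs measure, and $\eta$ satisfies the hypothesis of Lemma 4.3(3).

Take $f$ to be a point mass, for which $g\le C$ on large tori. The coordinates of $\eta_B$ are $0$ or $1$, and $K\to\infty$. Therefore $\eta_B$ equals a deterministic value $\zeta_B$ with probability $1-o(1)$. Also $\|a\|_\infty=o(R^d)$ by Lemma 4.3(1).

Let $D$ be one block, or two adjacent blocks in the same part. Make $D$ a new part and resample its spins from the spin law of a fixed minimizer of $\Phi_0$. By (5.1) and (5.2), $F_\Pi$ decreases by at least $E\mathcal G_D-o(R^d)$. The size $|\Pi|$ increases by at most $4$. Maximality gives

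$$E\mathcal G_D\le5\gamma W^{d-1}R^d.$$

For small $\theta$ we have $\gamma\ll\theta^{1-1/d}$. Lemma 5.1 then shows that $\zeta_B\ne0$ for every $B$, and that adjacent blocks in one part have the same $\zeta$.

Refine $\Pi$ according to $\zeta$. This leaves $|\Pi|$ unchanged. By (5.1), it increases $F_\Pi(\nu)$ by at most $o(R^d)|\Pi|$.

Apply Lemma 4.5 to each part $V$. By (5.1) we may take $\epsilon_z=C\sum_{x\in B,\,y\in B+z}\omega_{y-x}$. Since $p_z\le C|z|\operatorname{Per}V$, we have $\sum_z\epsilon_zp_z=o(R^d)\operatorname{Per}V$. The glued measure satisfies the hypothesis of Lemma 5.2. Averaging, and summing over $V$, we obtain

$$-F_\Pi(\nu)\le\log Z+\big(C\theta W^{d-1}R^d+o(R^d)\big)|\Pi|.$$

Lemma 4.3(2) applies with $v=\zeta$, and $\theta\ll\gamma$. Hence $\max\mathscr L\le\log Z+CK\tau|\mathbb T|$. This is (4.2) for $\xi=\eta$.

Now let $\mu'$ be a Gibbs state that is ergodic under block translations. By Lemma 4.4, $\eta_B$ equals a deterministic value with $\mu'$-probability $1-o(1)$.

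The free energy per site of $\mu'$ is at most $f_0+o(1)$, by comparison with a product measure. By (5.1) and (5.2), the spatial average of

$$\mu'\Big(U(u_x)+\sum_yJ_{x,y}|u_x-u_y|^2\Big)$$

is therefore $o(1)$. Lemma 5.1 shows that the deterministic value is some $e_i$. Moreover $m_x=\sum_yJ_{x,y}u_y+o(1)$, so $m_x-u_x$ tends to zero in spatially averaged mean square. The spatial average of $\mu'(\operatorname{dist}(m_x,M_i)^2)$ is thus at most $\theta+o(1)$.

Every ergodic state is the average of the translates of such a $\mu'$. Taking $\theta<\epsilon$ completes the proof. ∎

## 6. Proofs: Phase transitions

*Proof of (1.2).* Put $b(k)=\min\{1,R|k|\}$. We have $\sum_{|z|_\infty\le R}J_z\sin^2(k\cdot z/2)\ge c'b(k)^2$, and $|\sin(k\cdot z/2)|\le Cb(k)$ in this sum. The denominator in $\mathscr I_{3/2}$ is therefore at least $c''b(k)^{3/2}$. Since $d>3/2$, the region $|k|\le1/R$ contributes at most $CR^{-d}\le C'\|J\|_2^2$. The rest contributes at most $C\|J\|_2^2$, by Parseval's identity. ∎

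*Proof of Corollary 3.4.* Take $\epsilon$ smaller than half the distance between $\mathcal M^+$ and $\mathcal M^-$, and smaller than the distance from $\mathcal M^\pm$ to $\{t=\mp1\}$. Let $I^\pm$ be the set of $t$ for which some ergodic state satisfies the asserted bound with $\mathcal M^\pm$. No state can satisfy both bounds.

Cover the path by finitely many of the neighborhoods from Theorem 3.2 or Theorem 3.3. Each component of the minimizers at a given $t$ lies in one of $\mathcal M^\pm$, so $I^+\cup I^-=[-1,1]$. By the choice of $\epsilon$, we have $\pm1\in I^\pm$.

Both sets are closed. Indeed, a weak limit of such states is a translation-invariant Gibbs state obeying the same bound, and so one of its ergodic components obeys it too. By connectedness, $I^+\cap I^-\neq\emptyset$. ∎

*Proof of Corollary 3.5.* We use the mean-field facts recalled in [5, Sect. 2.2]. The minimizer is the uniform vector for $\beta<\beta_{\rm MF}$, and there are $q$ ordered minimizers for $\beta>\beta_{\rm MF}$. At $\beta_{\rm MF}$ the minimizers are the uniform vector and the permutations of

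$$\Big(1-\frac1q,\frac1{q(q-1)},\dots,\frac1{q(q-1)}\Big).$$

At each of these points the covariance matrix $\operatorname{diag}(m)-mm^{\mathsf T}$ has largest eigenvalue $1/q$. Also $\beta_{\rm MF}<q$, because $2\log y<y-1/y$ for $y=q-1>1$. So all these minimizers are nondegenerate.

Corollary 3.4, applied to a short interval around $\beta_{\rm MF}$, gives a value of $\beta$ with a disordered and an ordered ergodic state. Permuting the colors gives $q$ ordered states.

By (3.2), the values of $\Phi$ on the ordered and disordered branches differ by at most $C\mathscr E$ at this $\beta$. They agree at $\beta_{\rm MF}$. Their derivatives in $\beta$ are $-\frac12|\bar m'|^2$, which differ between the two branches. Hence $|\beta-\beta_{\rm MF}|\le C\mathscr E$. The estimate on the magnetizations follows from (3.2) and the smoothness of the branches. ∎
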